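\documentclass[a4paper]{llncs}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fam}{\mathcal{C}}
\newcommand{\ideal}{\mathfrak{a}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ass}{Ass}

\title{An Algebraic Approach to Tilings with Integer Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We consider finite translation-invariant systems of linear equations whose
unknowns are integer arrays on $\Z^d$. Tilings with integer weights are the
basic example. Greenfeld and Tao proved that, in dimension two, a single such
equation with a periodic right side has a periodic solution whenever it has a
bounded one. They left open whether this holds in higher dimensions, and
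whether solvability is decidable. We answer both questions positively, in
every dimension and for arbitrary systems. Boundedness can be weakened to
sublinear growth, which is optimal, and the periodic solution can be chosen to
agree with the given one on any finite set. The proof extends the annihilating
polynomials of Kari and Szabados from a single configuration to a module of
configurations.
\end{abstract}

\section{Introduction}

Let $f\colon\Z^d\to\Z$ be finitely supported, and think of it as a tile whose
cells carry weights. Place $a_v$ copies of the tile at each position $v$, where
the integer $a_v$ may be negative. The result is a prescribed array
$g\colon\Z^d\to\Z$ exactly when
\begin{equation}
\label{eq:tiling}
f*a=g.
\end{equation}
An array is \emph{strongly periodic} if it is invariant under a subgroup of
finite index in $\Z^d$. We take $g$ strongly periodic, for instance $g=1$, and
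ask when (\ref{eq:tiling}) has a bounded integer solution $a$.

The difficulty lies in asking for boundedness and integrality together.

\begin{example}
\label{ex:small}
The equation $a_{v-1}-4a_v+a_{v+1}=1$ on $\Z$ has the bounded solution
$a=-1/2$. It also has integer solutions, with $a_0$ and $a_1$ arbitrary, but
all of them grow exponentially. The equation $a_v-a_{v-1}=1$ has the integer
solution $a_v=v$ of linear growth, and no periodic solution. \qed
\end{example}

\subsection*{The integer tiling problem}

If $f$ and $a$ are indicator functions and $g=1$, then (\ref{eq:tiling})
describes an ordinary tiling. The conjecture that such a tiling can always be
replaced by a strongly periodic one~\cite{LW} is true for $d=2$~\cite{Bha}. It
is false for large $d$~\cite{GTcounter}, and a counterexample for $d=3$ has
recently been given in~\cite{OpenAI}.

Greenfeld and Tao~\cite{GTvariants} introduced the version with integer
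weights. For $g=0$ they showed, following Austin, that a non-zero bounded
integer solution yields a non-zero strongly periodic one, and that its
existence is decidable. For general $g$ they proved that a bounded integer
solution yields a strongly periodic one when $d=2$. Two questions
remained open~\cite{GTvariants,TaoBlog}.

\begin{problem}[Periodicity]
\label{prob:periodic}
Let $d\ge3$. If (\ref{eq:tiling}) has a bounded integer solution, must it have
a strongly periodic integer solution?
\end{problem}

\begin{problem}[Decidability]
\label{prob:decide}
Is there an algorithm that decides, given $f$ and $g$, whether
(\ref{eq:tiling}) has a bounded integer solution?
\end{problem}

Problem~\ref{prob:decide} was open even for $d=2$. Wang's classical
argument~\cite{Wang} derives decidability from periodicity, but it needs a
compact space of candidates, and here no bound on $a$ is given. As far as we
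know, the results of~\cite{GTvariants} are the best previous ones on both
problems.

\subsection*{Several tiles}

Allowing several tiles, or matching rules between tiles, turns
(\ref{eq:tiling}) into a system $Fa=g$ with several unknown arrays. With
entries restricted to $0$ and $1$, such systems contain the domino problem.
Periodicity and decidability then both fail in the plane~\cite{Berger}. Signed
tilings of \emph{finite} regions have long been studied by algebraic
means~\cite{Barnes,CL}. Our concern is with signed tilings of the whole lattice
whose weights stay small.

\subsection*{Results and method}

We solve both problems, for all systems and in all dimensions
(Theorem~\ref{thm:main} and Corollary~\ref{cor:groups}). If $Fa=g$ has an
integer solution with $a_v=o(|v|)$, then it has a strongly periodic integer
solution that agrees with $a$ on any prescribed finite set. Whether such a
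solution exists is decidable. By Example~\ref{ex:small}, $o(|v|)$ cannot be
replaced by $O(|v|)$. More generally, growth $o(|v|^{s+1})$ gives a
quasi-polynomial solution of degree at most $s$.

The key idea is due to Kari and Szabados~\cite{KS}. They view an array as a
formal power series and study the ideal of polynomials that annihilate it. If
the array takes finitely many integer values, the congruence
$f(X^p)\equiv f(X)^p \pmod p$ makes this ideal stable under many dilations. A
non-zero annihilator then produces one that is a product of binomials $X^v-1$.
Related dilation arguments appear in~\cite{Tijdeman} and~\cite{GTvariants}.

We first extend this theorem to unbounded arrays, with binomials that do not
depend on the array (Theorem~\ref{thm:binomials}). Instead of splitting a
solution into periodic summands, we then decompose the module of linear forms
in the solution (Theorem~\ref{thm:embedding}). This lets us lift periodic
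solutions modulo $q$ to periodic solutions over $\Z$
(Theorem~\ref{thm:extension}). The use of modules and associated primes follows
the theory of algebraic $\Z^d$-actions, where periodic points with values in a
compact group are known to be dense~\cite{KitchensSchmidt}. As
in~\cite{GTvariants}, the algorithm uses a theorem of Mann on roots of unity.
We give no explicit bound on the period.

\section{Configurations, Annihilators and Modules}

Fix $d\ge1$ and let $R=\Z[x_1^{\pm1},\dots,x_d^{\pm1}]$. For $v\in\Z^d$ write
$X^v=x_1^{v_1}\cdots x_d^{v_d}$ and $|v|=\max_i|v_i|$. For a Laurent polynomial
$f=\sum f_vX^v$ put $\|f\|=\sum|f_v|$ and $f(X^n)=\sum f_vX^{nv}$. The
\emph{radius} of $f$ is the largest $|v|$ with $f_v\ne0$.

For a subgroup $L\le\Z^d$, let $\Z[L]$ be the subring spanned by the $X^v$ with
$v\in L$. Let $I_n(L)$ be the ideal, of $R$ or of $\Z[L]$, generated by the
binomials $X^{nv}-1$ with $v\in L$. It suffices to let $v$ run over a basis of
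$L$. We abbreviate $I_n=I_n(\Z^d)$.

A \emph{configuration} is a formal series $w=\sum_{v\in\Z^d}w_vX^v$ with
complex coefficients. It is \emph{integral} if they are integers.
Multiplication by a Laurent polynomial is convolution. A \emph{vector
configuration} is a tuple $c=(c_1,\dots,c_k)$ of configurations, and a row
$f\in R^k$ acts on it by $f\cdot c=\sum f_ic_i$. For a family $\fam$ of vector
configurations, let
\[
\Ann(\fam)=\{\,f\in R^k \mid f\cdot c=0\text{ for all }c\in\fam\,\}.
\]
This is a submodule of $R^k$. For a single $c$ we write $\Ann(c)$.

An integer $s\ge0$ is fixed throughout. The case $s=0$ is enough for
Problems~\ref{prob:periodic} and~\ref{prob:decide}.
\begin{itemize}
\item A configuration $w$ is \emph{tame} if it is integral and
$w_v=o(|v|^{s+1})$ as $|v|\to\infty$. Tame configurations form an $R$-module.
\item A configuration $w$ is \emph{regular} if $I_n^{s+1}w=0$ for some $n\ge1$.
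Equivalently, on each coset of $n\Z^d$ it is given by a polynomial of degree at
most $s$.
\end{itemize}
Both terms apply to vector configurations componentwise. Integral regular
configurations are tame. For $s=0$, regular means strongly periodic.

Let $N\le R^k$ be a submodule, $M=R^k/N$, and let $e_1,\dots,e_k$ be the
standard basis of $R^k$. Integral vector configurations $c$ with
$N\subseteq\Ann(c)$ correspond bijectively to additive maps
$\lambda\colon M\to\Z$, by
\begin{equation}
\label{eq:duality}
\lambda(f+N)=(f\cdot c)_0,\qquad (c_i)_v=\lambda(X^{-v}e_i+N).
\end{equation}
Here $c$ is regular if and only if $\lambda$ vanishes on $I_n^{s+1}M$ for some
$n$. In that case we call $\lambda$ regular too. A sum of two regular maps is
regular.

A \emph{pattern} is a map $\rho\colon D\to\Z$ on a finite set
$D\subseteq\Z^d\times\{1,\dots,k\}$. We say that $c$ \emph{extends} $\rho$ if
$(c_i)_v=\rho(v,i)$ on $D$. Let $R_D$ be the additive subgroup of $R^k$ with
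basis $X^{-v}e_i$, $(v,i)\in D$. We also regard $\rho$ as an additive map on
$R_D$. Then $c$ extends $\rho$ exactly when $\rho(f)=(f\cdot c)_0$ for all
$f\in R_D$.

We need some standard commutative algebra~\cite[Chapters 3--5]{Eisenbud}. The
set $\Ass M$ of \emph{associated primes} of a module $M$ consists of the prime
ideals that are annihilators of elements of $M$.

\begin{lemma}
\label{lem:algebra}
Let $M$ be a finitely generated module over $\Z[L]$, where $L\le\Z^d$.
\begin{enumerate}[(a)]
\item The set $\Ass M$ is finite and contains the minimal primes over the
annihilator of $M$. Every non-zero submodule of $M$ has an element with a prime
annihilator.
\item Let $M$ be a submodule of a finitely generated module $E$, and let
$J\le M$ be a submodule of finite index. Then $M\cap\ideal E\subseteq J$ for
some ideal $\ideal$ of finite index, and $\ideal$ contains $I_n(L)$ for some
$n$.
\item Every non-zero element of $M$ lies outside some submodule of finite
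index.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is \cite[Theorem 3.1]{Eisenbud}. Powers of an ideal of finite index
have finite index. So in (b), by the Artin--Rees lemma, a large power of the
annihilator of $M/J$ serves as $\ideal$. The monomials have finite order in the
finite ring $\Z[L]/\ideal$, which gives $n$. In (c), take a maximal ideal
$\mathfrak m$ containing the annihilator of the element. By Krull's
intersection theorem the element lies outside some $\mathfrak m^tM$. This
submodule has finite index, since $\Z[L]/\mathfrak m$ is finite by the
Nullstellensatz over $\Z$. \qed
\end{proof}

\section{Annihilators of Tame Configurations}

The dilation argument of~\cite{KS} uses a prime larger than a bound on the
configuration. We have no such bound. Instead we apply the Frobenius congruence
many times with one fixed prime, and then pass to the radical.

\begin{lemma}
\label{lem:frobenius}
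Let $w$ be tame and let $f\ne0$ be an element of $\Ann(w)$ that is non-negative
on the unit torus $|x_1|=\dots=|x_d|=1$. If $p>\|f\|$ is a prime, then some
power of $f(X^p)$ annihilates $w$.
\end{lemma}

\begin{proof}
Write $\varphi=f(X^p)$, $A=\|f\|$ and $\sigma=s+1$. Implied constants below do
not depend on $j$.

Suppose $y$ is integral and $fy=0$. Since $\varphi\equiv f^p\pmod p$, the
configuration $\varphi y/p$ is integral, and it is again annihilated by $f$. By
induction, all coefficients of $\varphi^jw$ are divisible by $p^j$. Those in
positions $|v|\le j^4$ are $O(A^jj^{4\sigma})$, and $A<p$. Hence for all large
$j$,
\begin{equation}
\label{eq:local}
(\varphi^jw)_v=0\qquad\text{whenever }|v|\le j^4.
\end{equation}

It remains to replace $j$ by a fixed exponent. Put $J=2(d+\sigma)$ and
\[
U_j(t)=1-(1-t/A)^{j^2},\qquad
\varepsilon_j=\varphi^J\bigl(1-U_j(\varphi)^j\bigr).
\]
Fix $v\in\Z^d$. Since $t$ divides $U_j(t)$, the product
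$\varphi^JU_j(\varphi)^j$ equals $\varphi^j$ times a rational Laurent
polynomial of radius $O(j^3)$. So (\ref{eq:local}) gives
$(\varphi^Jw)_v=(\varepsilon_jw)_v$ for large $j$.

On the unit torus $\varphi$ takes values $t\in[0,A]$, and for such $t$,
\[
0\le t^J\bigl(1-U_j(t)^j\bigr)\le j\,t^Je^{-tj^2/A}=O(j^{1-2J}).
\]
The coefficients of $\varepsilon_j$ are its Fourier coefficients, so they obey
the same bound. As $\varepsilon_j$ has radius $O(j^3)$,
\[
(\varepsilon_jw)_v=O\bigl(j^{1-2J}\cdot j^{3d}\cdot j^{3\sigma}\bigr)
=O(j^{1-d-\sigma}).
\]
This tends to $0$. Thus $(\varphi^Jw)_v=0$ for every $v$. \qed
\end{proof}

\begin{theorem}
\label{thm:binomials}
Let $L\le\Z^d$ and $0\ne h\in\Z[L]$. There are non-zero vectors
$v_1,\dots,v_m\in L$, depending only on $h$, such that
\[
(X^{v_1}-1)^{s+1}\cdots(X^{v_m}-1)^{s+1}
\]
annihilates every tame configuration annihilated by $h$.
\end{theorem}

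\begin{proof}
Let $f=h(X)h(X^{-1})=\sum f_vX^v$. This polynomial lies in $\Z[L]$, is
non-negative on the unit torus, and has $f_0>0$. Put
\[
r=\|f\|!\,,\qquad S=\{\,v\ne0\mid f_v\ne0\,\},\qquad
\delta=\prod_{v\in S}(X^{rv}-1).
\]
Let $w\ne0$ be tame with $hw=0$. We show that $\delta^{s+1}w=0$.

Let $P$ be a minimal prime over $\Ann(w)$. By Lemma~\ref{lem:algebra}(a),
$P=\Ann(y)$ for some $y\in Rw$, and $y$ is tame. We have $f\in P$. Suppose
$f(X^n)\in P$ and $p$ is a prime not dividing $r$. Lemma~\ref{lem:frobenius}
applies to $y$ and $f(X^n)$, and since $P$ is prime it gives $f(X^{np})\in P$.
By induction on the number of prime factors, $f(X^{1+ir})\in P$ for all
$i\ge0$.

Expand $Q(t)=\prod_{v\in S}(t-X^{rv})=\sum_iQ_it^i$ with $Q_i\in R$. Then $P$
contains
\[
\sum_iQ_i\,f(X^{1+ir})=\sum_vf_vX^vQ(X^{rv})=f_0\,Q(1)=\pm f_0\,\delta.
\]
So $f_0\delta y=0$, and therefore $\delta\in P$. This holds for every minimal
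prime over $\Ann(w)$. Hence $\delta^jw=0$ for some $j$.

Finally, suppose a tame configuration is annihilated by a power of $X^u-1$,
where $u\ne0$. Along each line $v+\Z u$ it is then a polynomial, of degree at
most $s$ by tameness. So $(X^u-1)^{s+1}$ already annihilates it. Applying this
to the factors of $\delta^j$ one at a time, we obtain $\delta^{s+1}w=0$. \qed
\end{proof}

\section{Structure of the Module of a Tame Family}
\label{sec:structure}

In this section $\fam$ is any family of tame vector configurations with $k$
components, and
\[
M=R^k/\Ann(\fam).
\]
For $m\in M$ and $c\in\fam$, the configuration $m\cdot c$ is well defined and
tame. We have $m=0$ if and only if $m\cdot c=0$ for all $c\in\fam$. In
particular, $M$ is torsion-free as an abelian group.

We first show that each associated prime splits the lattice into directions
that are periodic and directions that satisfy no relation at all.

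\begin{lemma}
\label{lem:prime}
For each $P\in\Ass M$ there are a decomposition $\Z^d=H\oplus L$ and an integer
$n\ge1$ such that $I_n(H)\subseteq P$ and $P\cap\Z[L]=0$.
\end{lemma}

\begin{proof}
The vectors $v$ with $X^v-1\in P$ form a subgroup $H_0$. Let $H$ consist of the
vectors that have a positive multiple in $H_0$. Then $\Z^d/H$ is torsion-free,
so $H$ has a complement $L$. Choose $n$ with $nH\subseteq H_0$.

Let $P$ be the annihilator of $m\in M$, and suppose $0\ne h\in P\cap\Z[L]$.
Then $h$ annihilates all the configurations $m\cdot c$ with $c\in\fam$. By
Theorem~\ref{thm:binomials}, a single product of binomials $X^v-1$ with
$0\ne v\in L$ annihilates them all, and so lies in $P$. As $P$ is prime, one of
the binomials lies in $P$. This contradicts $H\cap L=0$. \qed
\end{proof}

The growth condition has a second consequence: a periodic configuration cannot
be a difference of high order of tame configurations.

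\begin{lemma}
\label{lem:average}
Let $P,H,n$ be as in Lemma~\ref{lem:prime}. If $m\in M$ has annihilator $P$,
then $m\notin I_n(H)^{s+1}M$.
\end{lemma}

\begin{proof}
Suppose $m\in I_n(H)^{s+1}M$. Let $u_1,\dots,u_e$ be a basis of $nH$. Take
$c\in\fam$ and put $y=m\cdot c$. Then $y$ is a finite sum of terms $\psi y'$,
where $y'$ is tame and $\psi$ is a product of $s+1$ binomials $X^{u_i}-1$.
Consider the averaging polynomials
\[
B_T=\prod_{i=1}^e\frac{1+X^{u_i}+\dots+X^{(T-1)u_i}}{T}.
\]
Since $I_n(H)\subseteq P$, we have $B_Ty=y$. Also
$\|B_T(X^{u_i}-1)\|\le2/T$. So $B_T^{s+1}\psi$ has norm at most $(2/T)^{s+1}$
and radius $O(T)$. For fixed $v$ and $T\to\infty$ this gives
\[
(B_T^{s+1}\psi y')_v=(2/T)^{s+1}\cdot o(T^{s+1})\longrightarrow0.
\]
Hence $y=0$. As $c$ was arbitrary, $m=0$, which is impossible because $P\ne R$.
\qed
\end{proof}

Call an $R$-module $E$ \emph{layered} if, for some decomposition
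$\Z^d=H\oplus L$ and some $n\ge1$, we have $I_n(H)^{s+1}E=0$ and $E$ is finitely
generated and torsion-free over $\Z[L]$.

\begin{theorem}[Embedding theorem]
\label{thm:embedding}
The module $M$ embeds in a finite direct sum of layered modules.
\end{theorem}

\begin{proof}
For $P\in\Ass M$ take $H,L,n$ from Lemma~\ref{lem:prime}, and put
\[
N_P=\{\,m\in M\mid hm\in I_n(H)^{s+1}M\text{ for some }0\ne h\in\Z[L]\,\}.
\]
This is an $R$-submodule. The quotient $E_P=M/N_P$ is torsion-free over $\Z[L]$
and is annihilated by $I_n(H)^{s+1}$. For $v\in H$, the monomial $X^v$ acts on
$E_P$ as a root of the monic polynomial $(t^n-1)^{s+1}$. So $E_P$ is finitely
generated over $\Z[L]$, and it is layered.

Suppose the kernel $\bigcap_PN_P$ of $M\to\bigoplus_PE_P$ is non-zero. By
Lemma~\ref{lem:algebra}(a) it contains an element $m$ whose annihilator is some
$P\in\Ass M$. Since $m\in N_P$, we have $hm\in I_n(H)^{s+1}M$ with
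$0\ne h\in\Z[L]$. But $h\notin P$ and $P$ is prime, so $hm$ also has
annihilator $P$. This contradicts Lemma~\ref{lem:average}. \qed
\end{proof}

\section{Solving the Integer Tiling Problem}

It is easy to find periodic solutions modulo an integer, because finitely
generated $R$-modules have many finite quotients. We use
Theorem~\ref{thm:embedding} to lift these solutions to $\Z$, at the cost of a
larger period.

\subsection*{Lifting from Finite Quotients}

We keep $\fam$ and $M$ as in Section~\ref{sec:structure}. A submodule $J$ of a
finitely generated $R$-module $E$ is \emph{admissible} if $E/J$ is torsion-free
as an abelian group and $I_n^{s+1}E\subseteq J$ for some $n$. Then $E/J$ is a
free abelian group of finite rank, and every additive map $E/J\to\Z$ is regular
as a map on $E$. The intersection of two admissible submodules is admissible.

\begin{lemma}
\label{lem:admissible}
Every submodule of finite index in $M$ contains an admissible submodule of $M$.
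\end{lemma}

\begin{proof}
We first prove the same statement for a layered module $E$, with data $H,L,n$.
Let $J\le E$ have finite index. Being finitely generated and torsion-free over
the domain $\Z[L]$, the module $E$ embeds in a free $\Z[L]$-module $\Phi$ of
finite rank. By Lemma~\ref{lem:algebra}(b) there is a multiple $n'$ of $n$ with
$E\cap I_{n'}(L)\Phi\subseteq J$. Let
\[
J'=\{\,m\in E\mid jm\in I_{n'}(L)E\text{ for some integer }j\ge1\,\}.
\]
This is an $R$-submodule with torsion-free quotient. It is admissible because
$I_{n'}^{s+1}\subseteq I_n(H)^{s+1}+I_{n'}(L)$. The abelian group
$\Phi/I_{n'}(L)\Phi$ is torsion-free, so $J'\subseteq I_{n'}(L)\Phi$. Thus
$J'\subseteq J$.

Now let $J\le M$ have finite index. By Theorem~\ref{thm:embedding},
$M\subseteq E=E_1\oplus\dots\oplus E_l$ with each $E_i$ layered.
Lemma~\ref{lem:algebra}(b) gives an ideal $\ideal$ of finite index in $R$ with
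$M\cap\ideal E\subseteq J$. Each $\ideal E_i$ has finite index in $E_i$, so it
contains an admissible submodule $J_i$ of $E_i$. Then
$M\cap(J_1\oplus\dots\oplus J_l)$ is admissible in $M$ and is contained in $J$.
\qed
\end{proof}

\begin{theorem}[Extension theorem]
\label{thm:extension}
Let $W$ be a finitely generated additive subgroup of $M$. Let
$\lambda\colon W\to\Z$ be additive, with $\lambda(W\cap qM)\subseteq q\Z$ for
all $q\ge1$. Then $\lambda$ extends to a regular additive map $M\to\Z$.
\end{theorem}

\begin{proof}
Choose an admissible $J_0\le M$ for which $W\cap J_0$ has least rank. Suppose
$0\ne m\in W\cap J_0$. Lemmas~\ref{lem:algebra}(c) and~\ref{lem:admissible}
give an admissible $J_1$ with $m\notin J_1$. Since $M/J_1$ is torsion-free,
$W\cap J_0\cap J_1$ has smaller rank, a contradiction. So $W$ embeds in the
free abelian group $M/J_0$.

The elements of $M/J_0$ that have a positive multiple in $W$ form a direct
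summand $\overline W$. Choose $q\ge1$ with $q\overline W\subseteq W$. Any
additive map $W\to q\Z$ extends to a map $\overline W\to\Z$, and then to
$M/J_0$. Therefore
\begin{equation}
\label{eq:multiples}
\text{every additive map $W\to q\Z$ has a regular extension $M\to\Z$.}
\end{equation}

It remains to match $\lambda$ modulo $q$. The image of $W$ in $M/qM$ is finite.
By Lemma~\ref{lem:algebra}(c), applied to $M/qM$, there is a submodule
$J\supseteq qM$ of finite index in $M$ with $W\cap J=W\cap qM$. By hypothesis,
$\lambda$ induces an additive map $(W+J)/J\to\Z/q\Z$. The finite abelian group
$M/J$ has exponent dividing $q$, so this map extends to
$\bar\lambda\colon M/J\to\Z/q\Z$.

By Lemma~\ref{lem:admissible}, $J$ contains an admissible submodule $J_2$. The
group $M/J_2$ is free, so $\bar\lambda$ lifts to an additive map $M/J_2\to\Z$.
This is a regular map $\mu_1$ on $M$, and $\lambda-\mu_1$ maps $W$ into $q\Z$.
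By (\ref{eq:multiples}), $\lambda-\mu_1$ has a regular extension $\mu_2$. Then
$\mu_1+\mu_2$ is a regular extension of $\lambda$. \qed
\end{proof}

\begin{corollary}
\label{cor:dense}
If a tame vector configuration $c$ extends a pattern $\rho$, then some integral
regular vector configuration $c'$ extends $\rho$ and satisfies
$\Ann(c)\subseteq\Ann(c')$.
\end{corollary}

\begin{proof}
Take $\fam=\{c\}$. Let $D$ be the domain of $\rho$, let $W$ be the image of
$R_D$ in $M$, and let $\lambda(m)=(m\cdot c)_0$. This map is defined on all of
$M$, so its restriction to $W$ satisfies the hypothesis of
Theorem~\ref{thm:extension}. By (\ref{eq:duality}), the regular extension
corresponds to the required $c'$. \qed
\end{proof}

\subsection*{Recognizing the Forced Relations}

Let $F$ be a matrix over $R$ with $k$ columns. Let $\fam_F$ be the family of
integral regular solutions of $Fc=0$, and put $K=\Ann(\fam_F)$. The module $K$
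contains the rows of $F$ and may be larger. We show that membership in $K$ can
be tested.

A \emph{torsion point} is a point $z\in\C^d$ whose coordinates are roots of
unity. We identify it with the character $v\mapsto z^v$ of $\Z^d$. Mann's
theorem~\cite{Mann} says the following. Suppose
$b_1\zeta_1+\dots+b_l\zeta_l=0$, where the $b_i$ are non-zero rationals, the
$\zeta_i$ are roots of unity, and no proper non-empty subsum vanishes. Then
$(\zeta_i/\zeta_j)^r=1$ for all $i,j$, where $r$ is the product of the primes
not exceeding $l$.

\begin{lemma}
\label{lem:mann}
Given a finite set $\mathcal E\subseteq R$ and $h\in R$, one can decide whether
$h$ vanishes at all torsion points that are common zeros of $\mathcal E$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the set of differences of two exponent vectors occurring in the
same member of $\mathcal E$. Let $r$ be the product of the primes up to the
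largest number of terms in a member of $\mathcal E$. Consider the pairs
$(H,\chi)$, where $H\le\Z^d$ is generated by a subset of $\Delta$ and $\chi$ is
a character of $H$ with $\chi^r=1$. There are finitely many, and they can be
listed.

Let $Y(H,\chi)$ be the set of torsion points that restrict to $\chi$ on $H$. It
is a non-empty coset of the group of finite-order characters of $\Z^d/H$, and
these characters separate the elements of $\Z^d/H$. By linear independence of
characters, $f=\sum f_vX^v$ vanishes on $Y(H,\chi)$ if and only if
\begin{equation}
\label{eq:cosets}
\sum_{v\in H}f_{u+v}\,\chi(v)=0\qquad\text{for all }u\in\Z^d.
\end{equation}
This is a finite computation in a cyclotomic field. Call $(H,\chi)$ \emph{good}
if every member of $\mathcal E$ satisfies (\ref{eq:cosets}).

Let $z$ be a torsion point and a common zero of $\mathcal E$. Let $H$ be
generated by the $v\in\Delta$ with $z^{rv}=1$, and let $\chi$ be the restriction
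of $z$ to $H$. For $f\in\mathcal E$, split the sum $\sum f_vz^v=0$ into minimal
vanishing subsums. By Mann's theorem, the exponents in each subsum lie in one
coset of $H$. So (\ref{eq:cosets}) holds, and $(H,\chi)$ is good.

The torsion points that are common zeros of $\mathcal E$ thus form the union of
the sets $Y(H,\chi)$ over the good pairs. It suffices to test
(\ref{eq:cosets}) for $h$ and each good pair. \qed
\end{proof}

\begin{lemma}
\label{lem:member}
Given $s$, $F$ and $f\in R^k$, one can decide whether $f\in K$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the space of complex polynomials in $d$ variables of degree at
most $s$. The shift $\pi\mapsto\pi(\,\cdot-u)$ has an integer matrix $\tau_u$ in
the monomial basis of $\Pi$. Replace each entry $\sum h_uX^u$ of $F$ and of $f$
by the block $\sum h_uX^u\tau_u$. This gives matrices $\widetilde F$ and
$\widetilde f$ over $R$. For $s=0$ they are just $F$ and $f$.

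For a torsion point $z$ and $\pi\in\Pi^k$, let $[z,\pi]$ be the vector
configuration with coefficients $z^{-v}\pi(v)$. Then
$f\cdot[z,\pi]=[z,\widetilde f(z)\pi]$, and similarly for the rows of $F$. By
Fourier expansion on $\Z^d/n\Z^d$, the vector configurations annihilated by
$I_n^{s+1}$ are exactly the sums $\sum_z[z,\pi_z]$ over the torsion points of
order dividing $n$. The $\pi_z$ are unique.

The solutions of $Fc=0$ in this finite-dimensional space are defined by
rational linear equations in the coefficients of the polynomials that give $c$
on the cosets of $n\Z^d$. So they are spanned by integral solutions. It follows
that $f\in K$ if and only if
\[
\ker\widetilde F(z)\subseteq\ker\widetilde f(z)
\qquad\text{for every torsion point }z.
\]
This says that appending the rows of $\widetilde f$ to $\widetilde F$ does not
raise the rank at any torsion point. Equivalently, for each $j$, every
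$j\times j$ minor of the enlarged matrix vanishes at the torsion points where
all $j\times j$ minors of $\widetilde F$ vanish. Now apply
Lemma~\ref{lem:mann}. \qed
\end{proof}

We can now replace the compactness step of Wang's argument by a congruence
certificate.

\begin{theorem}
\label{thm:decide}
For a pattern $\rho$ with domain $D$, the following are equivalent.
\begin{enumerate}[(a)]
\item Some tame solution of $Fc=0$ extends $\rho$.
\item Some integral regular solution of $Fc=0$ extends $\rho$.
\item If $f\in R_D$, $f'\in R^k$ and an integer $q\ge0$ satisfy $f-qf'\in K$,
then $\rho(f)\in q\Z$.
\end{enumerate}
Given $s$, $F$ and $\rho$, one can decide whether these conditions hold.
\end{theorem}

\begin{proof}
Conditions (a) and (b) are equivalent by Corollary~\ref{cor:dense}. If
$c\in\fam_F$ extends $\rho$ and $f-qf'\in K$, then
$\rho(f)=(f\cdot c)_0=q\,(f'\cdot c)_0$. So (b) implies (c).

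Assume (c), and let $W$ be the image of $R_D$ in $M=R^k/K$. The case $q=0$ shows
that $\rho$ induces an additive map on $W$. The cases $q\ge1$ are the
hypothesis of Theorem~\ref{thm:extension} for the tame family $\fam_F$. By that
theorem and (\ref{eq:duality}), $\rho$ extends to an integral regular vector
configuration annihilated by $K$, and in particular by the rows of $F$. This is
(b).

For the algorithm, run two searches in parallel. The first lists the integral
regular vector configurations, each given by $n$ and finitely many rational
polynomials, and looks for a witness to (b). The second lists the triples
$(f,f',q)$ and uses Lemma~\ref{lem:member} to look for a violation of (c).
Exactly one of the searches succeeds. \qed
\end{proof}

\subsection*{Periodicity and Decidability}

\begin{theorem}
\label{thm:main}
Let $d\ge1$ and $s\ge0$. Let $F$ be an $l\times k$ matrix over $R$, and let $g$
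be an integral regular vector configuration with $l$ components.
\begin{enumerate}[(a)]
\item Suppose $Fa=g$ has an integral solution with $a_v=o(|v|^{s+1})$. Then it
has an integral regular solution that agrees with $a$ on any prescribed finite
set. For $s=0$ this solution is strongly periodic.
\item There is an algorithm that, given $d$, $s$, $F$ and $g$, decides whether
such a solution exists.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $n$ with $I_n^{s+1}g=0$. Consider the homogeneous system
\[
Fa-b=0,\qquad (x_i^n-1)^{s+1}b_j=0\quad(1\le i\le d,\ 1\le j\le l)
\]
in the unknown $c=(a,b)$. The second group of equations gives a two-sided
recurrence in each coordinate direction. So $b$ is determined by its values on
the cube $\{0,\dots,n(s+1)-1\}^d$. The solutions of $Fa=g$ therefore correspond
to the solutions $c$ that extend the pattern which sets $b=g$ on this cube.

Theorem~\ref{thm:decide} for this pattern gives (b). For (a), enlarge the
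pattern by the prescribed values of $a$ and apply the same theorem. \qed
\end{proof}

Problems~\ref{prob:periodic} and~\ref{prob:decide} are the case $k=l=1$, $s=0$.
Since systems are allowed, groups with torsion are covered as well.

\begin{corollary}
\label{cor:groups}
Let $G$ be a finitely generated abelian group. Let $f\colon G\to\Z$ be finitely
supported, and let $g\colon G\to\Z$ be invariant under a subgroup of finite
index. If $f*a=g$ has a bounded integer solution, then it has an integer
solution invariant under a subgroup of finite index. Whether it has a bounded
integer solution is decidable.
\end{corollary}

\begin{proof}
Write $G=\Z^d\times G_0$ with $G_0$ finite. For $d=0$ the equation is a finite
linear system over $\Z$. For $d\ge1$, a function on $G$ is a vector
configuration with $|G_0|$ components, and convolution by $f$ is a matrix over
$R$. Bounded integral configurations are tame and strongly periodic ones are
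bounded, so Theorem~\ref{thm:main} with $s=0$ gives both claims. \qed
\end{proof}

The periodic solution may need larger entries than the given one, and the
algorithm cannot be adapted to a prescribed bound.

\begin{example}
\label{ex:wang}
Let $T$ be a finite set of Wang tiles, and take one unknown $a_t$ on $\Z^2$ for
each $t\in T$. Require $\sum_ta_t=1$. Require also that, on every edge of the
grid, each colour receives the same total weight from the two adjacent cells.
The solutions with entries in $\{0,1\}$ are the tilings by $T$. By
Theorem~\ref{thm:main}, every tile set that tiles the plane, even an aperiodic
one, has a strongly periodic tiling with integer weights.

Now add unknowns $b_t$ with $a_t+b_t=1$. The integer solutions with all entries
of absolute value at most $1$ are again exactly the tilings. By Berger's
theorem~\cite{Berger}, their existence is undecidable, and they may exist
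without any of them being strongly periodic. \qed
\end{example}

\begin{thebibliography}{Ope26}

\bibitem[Bar82]{Barnes}
F.~W. Barnes. Algebraic theory of brick packing I.
\emph{Discrete Math.} 42 (1982), 7--26.

\bibitem[Ber66]{Berger}
R.~Berger. The undecidability of the domino problem.
\emph{Mem. Amer. Math. Soc.} 66 (1966).

\bibitem[Bha20]{Bha}
S.~Bhattacharya. Periodicity and decidability of tilings of $\Z^2$.
\emph{Amer. J. Math.} 142 (2020), 255--266.

\bibitem[CL90]{CL}
J.~H. Conway and J.~C. Lagarias. Tiling with polyominoes and combinatorial
group theory. \emph{J. Combin. Theory Ser. A} 53 (1990), 183--208.

\bibitem[Eis95]{Eisenbud}
D.~Eisenbud. \emph{Commutative Algebra with a View Toward Algebraic Geometry}.
Springer, 1995.

\bibitem[GT24]{GTcounter}
R.~Greenfeld and T.~Tao. A counterexample to the periodic tiling conjecture.
\emph{Ann. of Math.} 200 (2024), 301--363.

\bibitem[GT25]{GTvariants}
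R.~Greenfeld and T.~Tao. Some variants of the periodic tiling conjecture.
Preprint, arXiv:2505.06757, 2025.

\bibitem[KS15]{KS}
J.~Kari and M.~Szabados. An algebraic geometric approach to Nivat's conjecture.
In \emph{ICALP 2015}. Full version in \emph{Inform. and Comput.} 271 (2020).

\bibitem[KS89]{KitchensSchmidt}
B.~Kitchens and K.~Schmidt. Automorphisms of compact groups.
\emph{Ergodic Theory Dynam. Systems} 9 (1989), 691--735.

\bibitem[LW96]{LW}
J.~C. Lagarias and Y.~Wang. Tiling the line with translates of one tile.
\emph{Invent. Math.} 124 (1996), 341--365.

\bibitem[Man65]{Mann}
H.~B. Mann. On linear relations between roots of unity.
\emph{Mathematika} 12 (1965), 107--117.

\bibitem[Ope26]{OpenAI}
OpenAI. A translational tile with no fully periodic tiling in dimension three.
Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[Tao25]{TaoBlog}
T.~Tao. Some variants of the periodic tiling conjecture.
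Post on the blog \emph{What's new}, May 2025.

\bibitem[Tij95]{Tijdeman}
R.~Tijdeman. Decomposition of the integers as a direct sum of two subsets.
In \emph{Number Theory (Paris, 1992--1993)}, Cambridge Univ. Press, 1995.

\bibitem[Wan61]{Wang}
H.~Wang. Proving theorems by pattern recognition II.
\emph{Bell System Tech. J.} 40 (1961), 1--41.

\end{thebibliography}

\end{document}
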